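# Identification of All Sparse Time-Frequency Operators up to the Optimal Sparsity

Claude

*Autonomous unpublished manuscript*

*A linear combination of $k$ time-frequency shifts on $\mathbb C^n$ is to be determined from its action on one test signal. We prove that, for a random unimodular test signal, Basis Pursuit recovers all such matrices simultaneously and stably whenever $k\le cn/\log n$. Nothing is assumed about the support, the coefficients or the arithmetic of $n$, and no test signal permits a larger order of sparsity. The best earlier uniform guarantee known to us requires $k\lesssim n/\log^4 n$.*

## 1 Introduction

A wireless or radar channel with few propagation paths is modeled by a matrix with a sparse expansion in time-frequency shifts. Pfander, Rauhut and Tanner [13] observed that identifying such a matrix from its response to one test signal is a sparse recovery problem for a Gabor system. They proved guarantees for Basis Pursuit when the channel itself is random. In practice a test signal is chosen once and must then serve for every channel that occurs. We determine, up to a constant factor, how many paths this allows.

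Section 2 states the results and relates them to earlier work, and Section 3 collects tools. Sections 4–7 establish a covering number estimate for sparse combinations of time-frequency shifts. Section 8 deduces the recovery theorem from it.

## 2 Main results and context

Let $(T_ph)_q=h_{q+p}$ and $(M_\ell h)_q=e^{2\pi i\ell q/n}h_q$, with indices modulo $n$. For $\lambda=(\ell,p)\in G=\mathbb Z_n^2$ and $x\in\mathbb C^G$ put
$$\pi(\lambda)=M_\ell T_p,\qquad \Gamma_x=\sum_{\lambda\in G}x(\lambda)\pi(\lambda).$$
The random window $h^R$ has entries $n^{-1/2}\epsilon_q$, where the $\epsilon_q$ are independent and uniform on the unit circle. Given an observation $y$, Basis Pursuit solves
$$\min\|x'\|_1\quad\text{subject to}\quad\|\Gamma_{x'}h^R-y\|_2\le\varepsilon.\tag{2.1}$$

### 2.1 Earlier results

The main theorem of [13] gives recovery for $k\lesssim n/\log^2n$ with $h^R$, and for $k\lesssim n/\log n$ with the Alltop window in prime dimension. It assumes that the support and the phases of $x$ are random. Pfander and Rauhut [12] reached $k\lesssim n/\log n$ with $h^R$ for any one vector $x$ fixed before the window is drawn.

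Guarantees for all sparse $x$ at once have come from the restricted isometry property. Pfander, Rauhut and Tropp [14] proved it for $k\lesssim n^{2/3}/\log^2n$. Krahmer, Mendelson and Rauhut [8] proved it for $n\gtrsim k\log^2k\log^2n$.

Excess logarithms also occur for related ensembles. Mendelson, Rauhut and Ward [11] removed them for subsampled random convolutions with $k\lesssim\sqrt{n/\log n}$, by proving only a lower isometry bound. We follow them in this respect. For subsampled Fourier matrices, Burstein, Iosevich and Krause [4] recently obtained $k\log(2k)\log(2en/k)$ rows. That count is necessary for Walsh matrices [3], which suggests that further progress must use the structure of the underlying group.

### 2.2 Recovery at the optimal sparsity

**Theorem 2.1.** *There are absolute constants $c,C>0$ such that, for all $n\ge2$ and $1\le k\le cn/\log n$, the following holds with probability at least $1-2e^{-cn/k}$. For every $x\in\mathbb C^G$ and every $y$ with $\|\Gamma_xh^R-y\|_2\le\varepsilon$, each solution $x^\#$ of (2.1) satisfies*
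$$\|x-x^\#\|_2\le \frac{C}{\sqrt k}\min_{|\operatorname{supp}z|\le k}\|x-z\|_1+C\varepsilon .$$
*In particular, Basis Pursuit recovers every matrix $\Gamma$ with a $k$-sparse representation from $\Gamma h^R$.*

The order $n/\log n$ is optimal for every window. Indeed, if $\ell_1$-minimization recovers all $2s$-sparse vectors in $\mathbb R^N$ from $m$ real measurements, then $m\ge s\log(N/4s)/\log9$ [6]. Here $m=2n$ and $N=n^2$.

We do not determine the best constant, for which the experiments in [13] on random channels suggest the range $k\le n/(2\log n)$. We also make no claim about the Alltop window or about upper isometry bounds.

Theorem 2.1 follows from a lower isometry bound.

**Theorem 2.2.** *If $1\le k\le cn/\log n$, then with probability at least $1-2e^{-cn/k}$,*
$$\|\Gamma_xh^R\|_2\ge c\|x\|_2\qquad\text{whenever }\|x\|_1\le\sqrt k\,\|x\|_2 .$$

The central ingredient is deterministic. Let $\tau=\frac1n\operatorname{tr}$ and $\|x\|_{(4)}^4=\tau((\Gamma_x^*\Gamma_x)^2)$. Let $\mathcal S_k$ be the set of $k$-sparse vectors with $\|x\|_\infty\le1/k$.

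**Theorem 2.3.** *Let $n$ be sufficiently large and*
$$n\log^{-10}n\le k\le n\log^{10}n.\tag{2.2}$$
*For every $K\ge1$, the set $\mathcal S_k$ is covered by $n^{CK}$ balls of radius $C(kK)^{-1/4}$ in the norm $\|\cdot\|_{(4)}$.*

Maurey's empirical method, as used in [8, 16], gives $n^{CK\log n}$ balls. It draws $K\log n$ shifts and pays $\log n$ to name each. We split $x$ into parts and save a logarithm on each part, either by drawing fewer shifts or by locating them in a small known set.

## 3 Tools

### 3.1 Notation

The letters $c,C$ and the signs $\lesssim$, $O(\cdot)$ refer to absolute constants. We assume that $n$ is large, since Theorems 2.1 and 2.2 are void for bounded $n$ when $c$ is small. Put
$$b=\log n,\qquad\beta=\log b,\qquad R_0=e^{\beta^3},\qquad\delta_0=e^{-\beta^{41}}.$$
Condition (2.2) is in force in Sections 4–7.

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{S_q}$ for Schatten norms. The additive energy of sets is $E(A,B)=\|1_A*1_B\|_2^2$, with $E(A)=E(A,A)$. It satisfies $E(A,B)=E(A,-B)\le\sqrt{E(A)E(B)}$. The $\pi(\lambda)$ are orthonormal with respect to $\tau$, so
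$$\|x\|_{(4)}^2\le\|\Gamma_x\|\,\|x\|_2,\qquad\|x\|_{(4)}^4\le\|x\|_\infty^4E(\operatorname{supp}x).\tag{3.1}$$

Define the nondegenerate bicharacter $\omega$ by $\pi(\lambda)\pi(\mu)=\omega(\lambda,\mu)\pi(\mu)\pi(\lambda)$, and put $\hat w(\mu)=\sum_\lambda w(\lambda)\omega(\lambda,\mu)$. For unit vectors $u,v$ let $\xi_{uv}(\lambda)=\langle u,\pi(\lambda)v\rangle$. Parseval's identity and the tight frame identity $\sum_\mu\pi(\mu)uu^*\pi(\mu)^*=nI$ give
$$\sum_\mu|\langle\Gamma_w\pi(\mu)v,\pi(\mu)u\rangle|^2=n^2\|w\xi_{uv}\|_2^2,\qquad\sum_\mu|\langle\Gamma_w\pi(\mu)v,\pi(\mu)u\rangle|\le n\|\Gamma_w\|_{S_1}.\tag{3.2}$$
Moreover $\Gamma_{w\xi_{uv}}=\frac1n\sum_\mu\hat w(\mu)\pi(\mu)uv^*\pi(\mu)^*$. As a function of $\hat w$, this localization operator is a contraction for the $L^\infty$ norms and for the normalized $L^2$ norms. By interpolation,
$$\|w\xi_{uv}\|_{(4)}^4\le n^{-2}\sum_\mu|\hat w(\mu)|^4.\tag{3.3}$$

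### 3.2 Descriptions and sampling

We bound covering numbers by describing $x$ to a receiver in a sequence of messages. Each message comes from a finite set with a probability measure, its prior. The set and the prior may depend on earlier messages but not on $x$. For given $x$, certain messages are declared admissible. A message *costs* $H$ if the admissible ones have prior probability at least $e^{-H}$. Thus naming one of $M$ objects costs $\log M$. Whatever is determined by the messages is called *known*.

Suppose that the costs always add up to at most $H$, and that vectors with a common admissible sequence are within distance $\varepsilon$. Then $x$ is known up to $\varepsilon$. The sequences admissible for one $x$ have total prior probability at least $e^{-H}$. So a set with mutual distances greater than $\varepsilon$ has at most $e^H$ elements, and $e^H$ balls of radius $\varepsilon$ cover the class.

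*Accuracy $K$* means error $O((kK)^{-1/4})$ in $\|\cdot\|_{(4)}$. Theorem 2.3 asks for accuracy $K$ at cost $O(Kb)$.

Call $x$ *flat* if $\|x\|_1\le1$ and $\|x\|_\infty\le1/k$. Then $\|x\|_2^2\le1/k$. For $\|x\|_1\le1$, a *draw* from $x$ is the random vector $\zeta\delta_\lambda$, where $\lambda$ is chosen with probability $|x(\lambda)|$ and $\zeta\in\{\pm2,\pm2i\}$ has conditional mean $\operatorname{sgn}x(\lambda)$. With the remaining probability the draw is zero. A *$T$-sample* $z$ is the average of $T$ independent draws, so $\mathbb Ez=x$.

**Lemma 3.1.** *Let $a\ge1$, and let $x$ be supported in a known set $\Omega$ with $|\Omega|\le ke^a$. Assume $\|x\|_1\le1$ and $\sum|x|\log_+(k|x|)\le a$. Then sending $T$ draws with any prescribed property of probability at least $1/2$ costs $O(aT)$.*

*Proof.* Let the prior of a draw give mass $1/2$ to zero and be uniform on the other $4|\Omega|$ values. The positive part of the log-likelihood ratio of $T$ draws has mean $O(aT)$. It is therefore $O(aT)$ with probability at least $3/4$. Intersect this event with the prescribed one. $\square$

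The matrix Bernstein inequality gives $\mathbb E\|\Gamma_z-\Gamma_x\|\lesssim\sqrt{b/T}$ for $T\ge b$. This yields the *crude bound*: a flat $x$ supported in $\Omega$ can be described with operator norm error $K^{-1/2}$, hence to accuracy $K$, at cost $O(aKb)$.

### 3.3 Results from the literature

A symmetric coset progression of rank $r$ is a set $M=H+\{\sum_{i\le r}l_ig_i:|l_i|\le L_i\}$ with $H$ a subgroup. It is proper if these representations are unique.

**Lemma 3.2.** *If $E(S)\ge|S|^3/R$, there is a proper symmetric coset progression $M$ of rank $O(\log^62R)$ with $|M|\le(2R)^C|S|$, a translate of which contains at least $|S|e^{-C\log^72R}$ points of $S$.*

*Proof.* The Balog–Szemerédi–Gowers theorem [21] gives $A\subset S$ with $|A|\ge(2R)^{-C}|S|$ and $|A+A|\le(2R)^C|A|$. By Sanders [17, Theorem 1.1], $2A-2A$ contains a proper symmetric coset progression $M$ of the stated rank with $|M|\ge|A|e^{-C\log^72R}$. The Plünnecke–Ruzsa inequality bounds $|M|$ and $|A-M|$ by $(2R)^C|A|$. Some translate of $M$ contains at least $|A||M|/|A-M|$ points of $A$. $\square$

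**Theorem 3.3** (Talagrand [20, Section 4.1]; see also [23]). *Let $\mathcal K$ be the unit ball of a norm satisfying $\|\frac{x+y}2\|^2+\frac17\|\frac{x-y}2\|^2\le\frac12(\|x\|^2+\|y\|^2)$. Suppose that, in a second norm, $\mathcal K$ is covered by fewer than $2^{2^j}$ balls of radius $\rho2^{-j/4}$ for every $j\ge0$. Then there are nested partitions $\mathcal A_j$ of $\mathcal K$, with $|\mathcal A_j|\le2^{2^j}$, whose cells $A_j(x)\ni x$ satisfy, in the second norm,*
$$\sup_x\sum_j2^{j/2}\operatorname{diam}(A_j(x))^2\lesssim\rho^2.$$

We also use three moment inequalities. For a sum $X=\sum X_j$ of independent complex variables, Rosenthal's inequality gives $\mathbb E|X|^4\lesssim(\mathbb E|X|^2)^2+\sum\mathbb E|X_j|^4$. Combined with the Paley–Zygmund inequality, it shows that
$$\sum\mathbb E|X_j|^4\le|\mathbb EX|^4\quad\Longrightarrow\quad\mathbb P(|X|\ge\tfrac12|\mathbb EX|)\ge c.\tag{3.4}$$
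For independent centered vectors with $\|X_j\|_2\le U$ and for $q\ge2$, Talagrand's inequality [7, Section 8.9] gives
$$(\mathbb E\|X\|_2^q)^{1/q}\lesssim\mathbb E\|X\|_2+\sqrt q\sup_{\|u\|_2=1}(\mathbb E|\langle X,u\rangle|^2)^{1/2}+qU.\tag{3.5}$$
For independent standard Gaussians, Latała's theorem [9] gives
$$\Big\|\sum\kappa_{jls}g_jg_l'g_s''\Big\|_{L^q}\lesssim q\|\kappa\|_2+q^{3/2}\|\kappa\|_{\rm inj},\tag{3.6}$$
where $\|\kappa\|_{\rm inj}$ is the norm of $\kappa$ as a trilinear form on Euclidean spaces.

## 4 Containers for additive energy

The part of a set that carries its additive energy lies in a moderately larger set with a short description. For related structure theorems see [18]. The proof uses the fact that every subgroup of $G$ has two generators.

**Lemma 4.1.** *For every $R\ge1$ there is a family $\mathcal C(R)$ of at most $n^{CR}$ subsets of $G$, each of size at most $ke^{C\log^82R}$, with the following property. If $|S|\le k$, then $E(S\setminus\Omega)\le k^3/R$ for some $\Omega\in\mathcal C(R)$.*

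*Proof.* Call an element of $G$, or an integer in $[0,n^2]$, a symbol. We first prove the following claim.

*Claim.* Let $|S|=s$ and $E(S)=Ds^2=s^3/R$, and assume $E(A)\le D|A|^2$ for all $A\subset S$. Then $cs$ points of $S$ lie in a set of size at most $se^{C\log^82R}$ specified by $O(R)$ symbols.

Deleting a point from $S$ lowers the energy by at least $Ds$. Hence every $v\in S$ occurs in at least $Ds/4$ solutions of $v+y=y'+d$ with $y,y',d\in S$.

We maintain a specified set $\Omega$ and a subset $U\subset S\cap\Omega$ of size $u$. Initially they come from Lemma 3.2, which needs $O(\log^62R)$ symbols. Put $c_0=2^{-9}$.

Suppose first that $E(U,S)<c_0Dus$. For $d\in S$ let $P(d)$ be the probability that $d+y'-y\in U$, for independent uniform $y,y'\in S$. Then $\sum_dP(d)\ge u/4R$. On the other hand, for $V\subset S$ with $|V|\le8u$,
$$\sum_{d\in V}P(d)\le s^{-2}\sqrt{E(U,S)E(V,S)}\le u/8R .$$
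Choose $y_1,\dots,y_m,y_1',\dots,y_m'$ independently and uniformly in $S$. Let $N(d)$ count the pairs $(i,j)$ with $d+y_j'-y_i\in U$. Put $\mu(d)=m^2P(d)$ and $\theta=1+2mu/s$. Then $\mathbb EN=\mu$ and $\mathbb EN^2\le\theta\mu+\mu^2$, so $\mathbb P(N\ge1)\ge\mu/(\theta+\mu)$.

If $V=\{\mu\ge\theta\}$ has more than $8u$ points, the expected number of $d$ with $N(d)\ge1$ is at least $4u$. Otherwise it is at least $m^2u/(16R\theta)$, which exceeds $2u$ for $m=\lceil C(\sqrt R+Ru/s)\rceil$. So a suitable set $\Omega+\{y_i\}-\{y_j'\}$ contains at least $2u$ points of $S$. Take it as the new $\Omega$, and these points as the new $U$.

There are $O(\log^72R)$ such doublings. Each multiplies $|\Omega|$ by at most $CR^2$. Together they use $O(\sqrt R\log^72R+R)=O(R)$ symbols.

Eventually $E(U,S)\ge c_0Dus$. Now select translates of $U$ as long as one of them contains at least $c_0D/4$ uncovered points of $S$. This takes $O(R)$ translates. Let $S'$ be the covered part and $S''$ the rest. Then
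$$E(U,S'')=\sum_t|S''\cap(t+U)|^2\le c_0Dus/4 .$$
By the triangle inequality, $c_0Dus/4\le E(U,S')\le Du|S'|$. Thus $|S'|\ge c_0s/4$, and the corresponding translates of $\Omega$ prove the claim.

Now let $|S|\le k$. While $E(S)>k^3/R$, apply the claim to a nonempty subset $S_1$ maximizing $E(S_1)/|S_1|^2$, and delete the covered points. The parameter of $S_1$ satisfies $1\le R_1\le|S_1|R/k$. The sizes $|S_1|$ add up to $O(k)$, so the $R_1$ add up to $O(R)$. Let $\Omega$ be the union of the sets obtained. $\square$

## 5 Sampling shifts that do not commute

### 5.1 A norm estimate

For flat $x$ put $p=|x|$ and
$$\alpha(x)=\max_t\sum_\lambda p(\lambda)|\hat p(\lambda+t)|^2 .$$
This measures how far the shifts in $x$ commute. By Cauchy–Schwarz, Parseval and (2.2),
$$E(\operatorname{supp}x)\le k^3/R_0\quad\Longrightarrow\quad\alpha(x)\le(n/k)R_0^{-1/2}\le R_0^{-1/3}.\tag{5.1}$$
The principle that noncommutativity removes the logarithm from matrix concentration is due to Tropp [22] and to Bandeira, Boedihardjo and van Handel [2]. We need a version for the parameter $\alpha$.

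**Lemma 5.1.** *If $z$ is a $T$-sample of a flat $x$ and $T\ge R_0$, then*
$$T(\mathbb E\|\Gamma_z-\Gamma_x\|)^2\lesssim\sqrt b+b\,\alpha(x)^{1/4}.$$
*If $\alpha(x)\le R_0^{-1/3}$, the left side is $O(1)$.*

*Proof.* Let $\lambda_i$ be the points drawn. By symmetrization, $\sqrt T\,\mathbb E\|\Gamma_z-\Gamma_x\|\lesssim\mathbb E\|H\|$, where
$$H=T^{-1/2}\sum_i(g_i\pi(\lambda_i)+\bar g_i\pi(\lambda_i)^*)$$
and the $g_i$ are standard complex Gaussians.

Condition on the $\lambda_i$. The map $\Phi(Y)=\mathbb E\,HYH$, defined on deterministic matrices, is positive and symmetric with respect to $\tau$. It multiplies $\pi(\mu)$ by $\varphi(\mu)=\frac2T\operatorname{Re}\sum_i\omega(\lambda_i,\mu)$. Put $\alpha'=\max_t\frac1T\sum_i\varphi(\lambda_i+t)^2\le4$. By Hoeffding's inequality, $\alpha'\lesssim\alpha(x)+\sqrt{b/T}$ outside an event of probability $1/n$.

Let $P=2\lceil b\rceil$ and $\|F\|_P=(\mathbb E\tau|F|^P)^{1/P}$. We claim that, for even $d$,
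$$\|\Phi(H^d)\|_P\le\kappa^d:=C^d+(Cd)^dP^{d/2}\sqrt{\alpha'}.\tag{5.2}$$

Expand $\mathbb EH^d$ into pairings. The noncrossing ones contribute at most $C^d$. In any other pairing, sum first over a pair that is crossed by a second pair. This produces a factor $\varphi(\pm\lambda_i+t)$, where $i$ is the index of the second pair and $t$ does not depend on $i$. So the pairing contributes at most $C^d\sqrt{\alpha'}$.

For the fluctuation of $F=\Phi(H^d)$, iterate the Maurey–Pisier inequality $\|F-\mathbb EF\|_P\le2\|DF(g)[g']\|_P$ from [15]. With independent copies $g^{(1)},\dots,g^{(d)}$ of $g$, this gives
$$\|F-\mathbb EF\|_P\le\sum_{e=1}^d2^e\big\|\mathbb E_gD^eF(g)[g^{(1)},\dots,g^{(e)}]\big\|_P .$$
The $e$-th term is a sum of at most $d^d$ multilinear Gaussian series, one for each placement of the derivatives and pairing of the other factors. Their coefficients have the form $\gamma T^{-e/2}\varphi(\mu)\pi(\mu)$, with $|\gamma|\le2^d$ and $\mu=\pm\lambda_{i_1}\pm\dots\pm\lambda_{i_e}$. Apply $e$ times the type 2 inequality $\|\sum g_iB_i\|_P\lesssim\sqrt P(\sum\|B_i\|_P^2)^{1/2}$, see [1]. This bounds each series by $C^dP^{e/2}\sqrt{\alpha'}$ and proves (5.2).

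Put $\rho=\|H\|_P$, so that $\mathbb E\|H\|\lesssim\rho$. Gaussian integration by parts gives
$$\rho^P\le\sum_{i=0}^{P-2}a_i,\qquad a_i=\mathbb E\tau(\Phi(|H|^i)|H|^{P-2-i}).$$
By the spectral theorem, $a_i=\int s^it^{P-2-i}\,d\nu(s,t)$ for a positive symmetric measure $\nu$ on $[0,\infty)^2$. Hence $(a_i)$ is symmetric and log-convex. Hölder's inequality gives $a_0\le2\rho^{P-2}$ and $a_d\le\kappa^d\rho^{P-2-d}$. For $2d\le P-2$ it follows that $a_i\le2\rho^{P-2}(\kappa/\rho)^i$ when $i\le d$, and $a_i\le a_d$ when $d\le i\le P-2-d$. Therefore
$$\rho\le2\kappa\qquad\text{or}\qquad\rho^2\le8+P(\kappa/\rho)^d.$$

Taking $d=2$ yields $\rho^2\lesssim\sqrt b+b\alpha'^{1/4}$. This shows that the exceptional event is negligible and proves the first assertion. For the second take $d=2\lceil\beta\rceil$. Then $(Cd)^dP^{d/2}=e^{O(\beta^2)}$, so $\kappa=O(1)$. Since $P2^{-d}=O(1)$, also $\rho=O(1)$. $\square$

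### 5.2 Supports on which all ambiguity functions are small

**Lemma 5.2.** *Let $x\in\mathcal S_k$. Suppose that, for all unit vectors $u,v$, fewer than $\delta_0k$ points of $S=\operatorname{supp}x$ satisfy $|\xi_{uv}|\ge\delta_0$. Then a $T$-sample with $T\ge R_0$ satisfies $T(\mathbb E\|\Gamma_z-\Gamma_x\|)^2\lesssim b^{15/16}$.*

*Proof.* Repeated use of Lemma 3.2 partitions $S$ into a set $S_0$ with $E(S_0)\le k^3/R_0$ and at most $W=e^{C\beta^{21}}$ pieces $S_j\subset t_j+M_j$. Here $|S_j|\ge k/W$, $|M_j|\le kW$, and $M_j$ has rank at most $r=O(\beta^{18})$.

Let $\varepsilon=W^{-10}$. Obtain $M_j'$ from $M_j$ by multiplying the side lengths by $\varepsilon/r$. Then $|M_j'|\ge n/W_1$, where $W_1=e^{\beta^{40}}$. Put
$$N_j=\{\lambda:|\omega(\lambda,y)-1|\le\tfrac1{100}\text{ for all }y\in M_j'\}.$$
Parseval's identity gives $|N_j-N_j|\le4n^2/|M_j'|$. Translation by an element of $M_j'$ moves the uniform probability measure $\mu_j$ on $M_j$ by at most $\varepsilon$ in $\ell_1$. Hence $|\hat\mu_j|\le100\varepsilon$ off $N_j$.

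Write $i\to j$ if some translate of $N_j$ contains at least $\varepsilon|M_i|$ points of $M_i$. If this fails, Schur's test bounds the squared norm of the kernel $\omega$ from $L^2(\mu_j)$ to $L^2(\mu_i)$ by $101\varepsilon$. The measure $p_j=|x|1_{S_j}$ is at most $W$ times a translate of $\mu_j$. So in this case $\sum_\lambda p_i(\lambda)|\hat p_j(\lambda+t)|^2\le101W^{-7}$ for all $t$.

Consequently, let $x'$ be the restriction of $x$ to a collection of pieces within which $\sum_{i\to j}\|p_i\|_1\le\theta$ for each $j$. The triangle inequality gives
$$\alpha(x')^{1/2}\le\theta^{1/2}+11W^{-2}.\tag{5.3}$$

We claim that there are no indices, distinct or not, with $i\to j$, $l\to j$ and $i\to l$.

Write $A\sim B$ if $|A|,|B|\ge nW_1^{-O(1)}$ and $|A-B|\le nW_1^{O(1)}$. Ruzsa's inequality $|A-B||Z|\le|A-Z||Z-B|$ shows that this relation is transitive. With $Z=M_i\cap(N_j+t)$, it also shows that $i\to j$ implies $M_i\sim N_j$. The three arrows would therefore give
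$$M_l'\sim M_l\sim N_j\sim M_i\sim N_l .$$
Thus a translate of $N_l$ contains $nW_1^{-O(1)}$ points of $M_l'$. Keep a fraction $1/81$ of them lying in a box of side less than $n/8$, and translate one of them to $0$. The resulting set $P\subset M_l+M_l$ satisfies $|\omega(y,y')-1|\le0.04$ for $y,y'\in P$. Also, for points of $P$, the element $2(y_1-y_2+y_3-y_4)$ vanishes only if $y_1-y_2+y_3-y_4$ does.

Since $|S_l-\{2y:y\in P\}|\le nW_1$, there is a $t$ for which $Y=\{y\in P:t+2y\in S_l\}$ has at least $nW_1^{-O(1)}$ elements. For $y=(\ell,p)$ define the operator $D(y)=\pi(\ell,0)\pi(0,2p)\pi(\ell,0)$. It is a unimodular multiple of $\pi(2y)$, and $D(y)D(y')=\omega(y,y')^2D(y+y')$. Hence $X=\sum_{y\in Y}D(y)$ satisfies $\tau(X^*X)=|Y|$ and $\tau((X^*X)^2)\ge E(Y)/2$. It follows that
$$\|\pi(t)X\|^2\ge\frac{|Y|^3}{2|Y+Y|}\ge|Y|^2W_1^{-O(1)}.$$
For the top singular vectors $u,v$ of $\pi(t)X$, at least $nW_1^{-O(1)}$ points of $S_l$ then satisfy $|\xi_{uv}|\ge W_1^{-O(1)}$. This contradicts the hypothesis and proves the claim.

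As long as there is a $j$ for which the remaining pieces $i\to j$ have total mass at least $b^{-1/4}$, remove these pieces as a group. There are at most $b^{1/4}$ groups, and by the claim no group contains an arrow. By (5.1) and (5.3), $S_0$ and each group have $\alpha\le R_0^{-1/3}$, while the remainder has $\alpha\lesssim b^{-1/4}$. A sample of $x$ restricts to a sample of each part. Lemma 5.1 now gives $\sqrt T\,\mathbb E\|\Gamma_z-\Gamma_x\|\lesssim b^{1/4}+b^{15/32}$. $\square$

## 6 Diffuse trigonometric polynomials

Call a flat $x$ *$\eta$-diffuse* if $\sum_{\lambda\in\Omega'}|x(\lambda)|\le\eta$ for every $\Omega'\in\mathcal C(1/\eta)$. We take
$$\eta=2^{-i},\qquad i_0\le i\le(\log\min(K,R_0))^{1/9},\tag{6.1}$$
where $i_0$ is a large constant. Then $b$ exceeds any fixed power of $1/\eta$, and $K$ exceeds any fixed power of $e^{i^8}$. This section improves the crude bound by a power of $\eta$ in the commutative setting.

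**Proposition 6.1.** *There is $c_1>0$ with the following property. Assume (6.1), and let $x$ be $\eta$-diffuse and supported in a known set $\Omega$ with $|\Omega|\le ke^a$, $a\ge1$. At cost $O(\eta^{c_1}aKb)$ one can make known a vector $x_0$ with*
$$n^{-2}\sum_\mu|\hat x(\mu)-\hat x_0(\mu)|^4\le\frac1{kK}.$$

### 6.1 Normalization and two lemmas

In this section only, we replace $x$ by $kx$ and use two measures on $G$. The measure $d\lambda$ is counting measure divided by $k$. The measure $du$ is $k/K$ times the uniform probability measure. Then
$$\mathcal Fw(u)=K^{1/2}\int w(\lambda)\omega(\lambda,u)\,d\lambda$$
is unitary from $L^2(d\lambda)$ to $L^2(du)$, and the goal becomes $\|\mathcal F(x-x_0)\|_4\le1$.

Let $\mathcal X$ be the symmetric convex set of rescaled $\eta$-diffuse vectors supported in $\Omega$. Its elements satisfy $\|x\|_1,\|x\|_\infty\le1$. A $T$-sample approximates $\mathcal Fx$ with pointwise variance at most $4K/T$ and expected uniform error $O(\sqrt{Kb/T})$.

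Put $\mathcal E(w)=\||w|*|w|\|_2^2$. Then $\mathcal E^{1/4}$ is subadditive, and
$$\|\mathcal Fw\|_4^4\le K\mathcal E(w),\qquad\mathcal E(w)\le\min(\|w\|_1^2\|w\|_2^2,\|w\|_{4/3}^4).$$

**Lemma 6.2.** *If $\|w\|_1,\|w\|_2\le B$ with $B\ge1$, there is a union $\Lambda$ of at most $2B\eta^{-1/9}$ members of $\mathcal C(1/\eta)$ with $\mathcal E(w1_{\Lambda^c})\lesssim B^6\eta^{1/9}$. Moreover $\mathcal E(x)\lesssim\eta^{1/9}$ for $x\in\mathcal X$.*

*Proof.* Let $\varepsilon=\eta^{1/9}$. The parts of $w$ where $|w|\le\varepsilon$ and where $|w|>1/\varepsilon$ have $\mathcal E$ at most $B^3\varepsilon$ and $B^6\varepsilon^2$, respectively. Split the remaining points into at most $2B/\varepsilon$ sets of at most $k$ points, and apply Lemma 4.1 to each. Outside its container, each set contributes at most $\eta^{1/4}/\varepsilon$ to $\mathcal E^{1/4}$. This proves the first assertion. For the second take $B=1$ and note that $\int_\Lambda|x|\le2\eta^{8/9}$. $\square$

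Choose parameters
$$Q\ll V\ll W\ll A\ll1/\eta,$$
each a sufficiently large fixed power of the preceding one. Thus $Q=\eta^{-c_1}$, and $Q$ is large because $i_0$ is. Exponents in expressions $W^C$ do not depend on the choice of $A$.

**Lemma 6.3.** *Let $x\in\mathcal X$ and $f=\mathcal Fx$, with $\|f\|_\infty\le Q$ and $\|f\|_4\ge\frac12$. For some $\gamma\in\{Q^{-3},V^{-3}\}$ one can make known, at cost $O(\gamma^2aKb/Q)$, a set $B$ of measure at most $A^C$ with $\|1_Bf\|_2\ge\gamma$.*

### 6.2 Proof of Proposition 6.1

First send a sample that determines $\mathcal Fx$ uniformly within $Q$. This costs $O(aKb/Q^2)$.

At each later stage, consider the closed convex hull of the vectors in $\mathcal X$ for which the messages so far are admissible. Let $x_0$ be its element of least $L^2$ norm. If $\|\mathcal F(x-x_0)\|_4\le1$, say so and stop.

Otherwise apply Lemma 6.3 to $(x-x_0)/2$, so that $\|1_B\mathcal F(x-x_0)\|_2\ge2\gamma$. Then send a sample that determines $1_B\mathcal Fx$ within $\gamma/2$ in $L^2$. It needs $O(KA^C)$ draws, whose cost is also $O(\gamma^2aKb/Q)$.

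Every point of the new hull is at distance at least $\gamma$ from $x_0$. So the least squared norm increases by at least $\gamma^2$. Hence $\sum\gamma^2\le1$ over all rounds, and the total cost is $O(aKb/Q)$. $\square$

### 6.3 Proof of Lemma 6.3

The receiver will compute a statistic that is large on a substantial part of the set where $f$ is large. It combines a few expensive draws on the $u$ side with many cheap draws on the $\lambda$ side.

Put $t=f|f|^2$ and $y=\mathcal F^{-1}t=K\,x*x*\tilde x$, where $\tilde x(\lambda)=\overline{x(-\lambda)}$. Then
$$\|t\|_1\le Q,\qquad\|y\|_2\le Q^2,\qquad\|t\|_\infty\le Q^3,\qquad\langle y,x\rangle=\|f\|_4^4\ge\tfrac1{16}.$$
Let $x_1=x1_{|y|\ge1/32}$ and $f_1=\mathcal Fx_1$, so that $|\langle t,f_1\rangle|\ge1/32$.

If $e^a\le K^{1/4}$, put $\Omega^+=\Omega$. Otherwise put $\Omega^+=\Omega\cup\{1_\Omega*1_\Omega*1_{-\Omega}\ge K^{-5}\}$. In both cases $\Omega^+$ is known and has measure at most $e^{24a}$.

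Suppose that $w$ is supported in $\Omega^+$, with $\|w\|_1\le1$ and $\|w\|_{16/15}\le A^2$. Jensen's inequality gives $\int|w|\log_+|w|\lesssim\log A$. So by Lemma 3.1 a draw from $w$ costs $O(a+\log A)$.

*Step 1: an alternative.* Suppose that $f_1=f'+f''+\mathcal Fw$, where
$$\|f'\|_\infty,\ \|f''\|_1\le Q^{-5},\qquad\operatorname{supp}w\subset\Omega^+,\qquad\|w\|_1\le1/V,\qquad\|w\|_{16/15}\le A.$$
With $O(KbQ^{10}/V^2)$ draws from $Vw$ we make known a function $F$ with $\|F-\mathcal Fw\|_\infty\le Q^{-5}$. Put $B=\{|F|\ge Q^{-2}\}$. On $B$ we have $|f_1|+|f''|\ge Q^{-2}/2$, so $B$ has measure $O(Q^4)$. Also $\int_{B^c}|tf_1|\le Q^{-2}+2/Q\le1/64$. Hence $\|1_Bt\|_2\ge1/64$, and the lemma holds with $\gamma=Q^{-3}$.

If there is no such decomposition, the separation theorem gives a function $\nu$ with
$$\|\nu\|_1,\|\nu\|_\infty\le Q^5,\qquad|\langle f_1,\nu\rangle|\ge1 .$$
Moreover, on $\Omega^+$ the function $m=\mathcal F^{-1}\nu$ is the sum of a function bounded by $V$ and a function of $L^{16}$ norm at most $1/A$. Since $\|m\|_2\le Q^5$, it follows that for $2\le q\le16$,
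$$\|m1_{\Omega^+\cap\{|m|>2V\}}\|_q\le2/A,\qquad\|m1_{\Omega^+}\|_q\lesssim VQ^5.\tag{6.2}$$
The remaining steps treat this case.

*Step 2: the mean statistic.* Let $y_1=y1_{|y|\le A}$. Apply Lemma 6.2 to $my_1$ with bound $A^2$, and send $\Lambda$ at cost $O(b\eta^{-2})$. The measure of $\Lambda$ is at most $K^{1/4}$. With $\psi=1_{\Omega^+\setminus\Lambda}$ and $g=\mathcal F(\psi y_1)$ we have
$$\mathcal E(\psi my_1)\lesssim A^{12}\eta^{1/9},\qquad\|g\|_2\le Q^2,\qquad\|g\|_4^4\lesssim K^{3/2}.\tag{6.3}$$

Only the last bound needs proof. The restriction of $y$ to a set of measure $O(K^{1/4})$ has transform $O(K^{5/8}Q^2)$ uniformly. Together with the $L^2$ bound, this settles the case $e^a\le K^{1/4}$. In the other case, $y-\psi y_1$ is the sum of such a restriction and of $y1_{(\Omega^+)^c}$. The latter is bounded by $K^{-4}$ and has $L^1$ norm at most $K$. So its transform has $L^2$ norm at most $K^{-3/2}$, sup norm at most $K^{3/2}$, and $L^4$ norm at most $1$. Finally $\|\mathcal Fy\|_4\le Q^3$.

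Put $\sigma_0=\mathcal F(\psi|m|^2y_1)$. By (6.2), $\|\sigma_0\|_2\lesssim V^2Q^2$. By diffuseness, the integral of $|x|^2$ over $\Lambda\cup\{|y|>A\}$ is at most $2A^2\eta^{8/9}+Q^4A^{-2}$. This set therefore contributes at most $1/2$ to $\langle x_1,m\rangle=\langle f_1,\nu\rangle$. By Cauchy–Schwarz, $|m|^2$ has integral at least $1/4$ over the rest of $\operatorname{supp}x_1$. Hence
$$\langle\sigma_0,t\rangle=\int\psi|m|^2|y_1|^2\ge2^{-12}.$$
Let $\theta=2^{-13}/Q$ and $B_0=\{|\sigma_0|\ge\theta\}$. Then $\int_{B_0}|\sigma_0t|\ge2^{-13}$, and so
$$\|1_{B_0}f\|_2\gtrsim V^{-2}Q^{-4}.\tag{6.4}$$

*Step 3: sampling $\nu$.* Let $T=\lceil K/W\rceil$. Let $Y_1,Y_2$ be independent copies of
$$\frac{K^{1/2}\|\nu\|_1}T\sum_{j\le T}\zeta_j\overline{\omega(\cdot,u_j)},$$
where the $(u_j,\zeta_j)$ are draws from $\nu/\|\nu\|_1$. Naming any values of $Y_1,Y_2$ costs $O(Kb/W)$. The variables $N_i=Y_i-m$ are centered and satisfy $\mathbb E|N_i|^4\lesssim W^4$ pointwise. Put
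$$Y=\psi Y_1\bar Y_2,\qquad\sigma=\mathcal F(Yy_1).$$
We claim that
$$\mathbb P(|\sigma(u)|\ge\theta/4)\ge c\qquad(u\in B_0).\tag{6.5}$$

For fixed $w$, both $\mathcal F(wY_i)(u)$ and $\mathcal F(w\bar Y_i)(u)$ are sums of $T$ independent terms. Their moduli are $2K^{1/2}\|\nu\|_1T^{-1}|\mathcal Fw(u\mp u_j)|$. So their fourth moments add up to
$$O(W^4K^{-1}\|\mathcal Fw\|_4^4).\tag{6.6}$$
For $w=\psi my_1$, this is far below $\theta^4$ by (6.3). Thus (3.4) shows that $|\mathbb E(\sigma(u)\mid Y_2)|\ge\theta/2$ with probability at least $c$.

Next, Rosenthal's inequality, integration in $u$ and Young's inequality give
$$\mathbb E\|\mathcal F(\psi\bar N_2y_1)\|_4^4\lesssim W^C\big(\|\nu\|_2^2\|g\|_2^4+K^{-1}\|g\|_4^4\big)\lesssim W^CK^{1/2}.$$
For $w=\psi\bar Y_2y_1$, the quantity (6.6) therefore has mean $O(A^C(\eta^{1/9}+K^{-1/2}))$. It is below $(\theta/2)^4$ outside an event of probability $c/2$. A second application of (3.4), conditionally on $Y_2$, proves (6.5).

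*Step 4: the receiver's estimate of $\sigma$.* Let $Z_1,Z_2,Z_3$ be the transforms of independent $T'$-samples of $x$, where $T'=\lceil Kb/W\rceil$. Their cost is $O(aKb/W)$. Write
$$\mathcal F^{-1}(Z_1\bar Z_2Z_3)=y_1+y_2+y_3+y_4 .$$
Here $y_2=y-y_1$, the term $y_4$ has transform $(Z_1-f)\overline{(Z_2-f)}(Z_3-f)$, and $y_3$ collects the six mixed terms. We bound the three errors, using $\mathbb E|Y|^2\lesssim\psi(|m|^2+W^2)^2$.

For $1\le q\le4/3$ we have $\|y_2\|_q\le Q^4A^{-1/2}$. By Hölder's inequality and (6.2),
$$\mathbb E\|Yy_2\|_1+\mathbb E\|Yy_2\|_{16/15}\lesssim W^3A^{-1/2}\le W^{-2}.\tag{6.7}$$

A mixed term with one factor $Z_i-f$ is a centered average of translates of $K^{1/2}\mathcal F^{-1}|f|^2$ or $K^{1/2}\mathcal F^{-1}f^2$. A term with two such factors is a doubly centered average of translates of $Kx$ or $K\tilde x$. The draws have density $|x|\le1$. So both $\sup\mathbb E|y_3|^2$ and $\int\mathbb E|y_3|^2$ are $O(Q^2K/T')$. Hence
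$$\mathbb E\|Yy_3\|_2^2\lesssim W^C/b.\tag{6.8}$$

For $y_4$, let $\lambda_j,\lambda_l',\lambda_s''$ be the points of the three samples. Put $\kappa_{jls}=T'^{-3/2}Y(\lambda_j-\lambda_l'+\lambda_s'')$, with value zero if one of the three draws is zero. Symmetrize in each sample, pass to Gaussians, and use (3.6) with $q=b$ at each $u$. The factors $\omega(\cdot,u)$ do not affect either norm of $\kappa$, so
$$\mathbb E\|\mathcal F(Yy_4)\|_\infty\lesssim W^{3/2}\big(b^{-1/2}\mathbb E\|\kappa\|_2+\mathbb E\|\kappa\|_{\rm inj}\big).$$
The point $\lambda_j-\lambda_l'+\lambda_s''$ has density $\rho=|x|*|x|*|\tilde x|$. It satisfies $\|\rho\|_1,\|\rho\|_\infty\le1$, and $\|\rho\|_2\lesssim\eta^{1/18}$ by Lemma 6.2. Thus $\mathbb E\|\kappa\|_2^2\lesssim W^C$.

Split $Y$ into $\psi N_1\bar N_2$ and the rest. The rest has second moment $O(\psi|m|^2(|m|^2+W^2))$, a function of $L^2$ norm $O(W^C)$. Its part of $\kappa$ therefore has expected Euclidean norm $O(W^C\eta^{1/36})$, and this also bounds its injective norm.

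For the other part, fix $j$, write $\mu_{ls}=\lambda_j-\lambda_l'+\lambda_s''$, and let $\kappa_j$ be the matrix $T'^{-1}(\psi N_1\bar N_2)(\mu_{ls})$. The injective norm is at most $(\operatorname{avg}_j\|\kappa_j\|_{S_4}^4)^{1/4}$. Taking the expectation over $N_2$ first bounds $\mathbb E\|\kappa_j\|_{S_4}^4$ by $O(W^4)$ times the average of
$$\big|\mathbb E_{N_1}\,N_1(\mu_{ls})\bar N_1(\mu_{l's})\bar N_1(\mu_{ls'})N_1(\mu_{l's'})\big|.$$
The terms with $l=l'$ or $s=s'$ form a fraction at most $2/T'$. In the others, the expectation consists of a fourth cumulant of size $O(W^4/K)$ and three products of covariances.

Each covariance is $O(W^2)$. The covariance at two points $\mu,\mu'$ is also at most
$$W^CK^{-1/2}\big(|\mathcal F^{-1}\nu'(\mu\pm\mu')|+|m(\mu)|\big),$$
where $\nu'$ is a fixed function with $|\nu'|\le4|\nu|$. Each of the three products contains a covariance in which some draw occurs in $\mu$ but not in $\mu'$. Averaging over that draw bounds the bracket by $\|\nu'\|_2+\|m\|_2$. So $\mathbb E\|\kappa_j\|_{S_4}^4\lesssim W^CK^{-1/2}$. Altogether,
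$$\mathbb E\|\mathcal F(Yy_4)\|_\infty\lesssim W^C(b^{-1/2}+\eta^{1/36}+K^{-1/8}).\tag{6.9}$$

*Step 5: conclusion.* Let $B_1=B_0\cap\{|\sigma|\ge\theta/4\}$. By (6.5), $\|1_{B_1}f\|_2\gtrsim\|1_{B_0}f\|_2$ with probability at least $c$. By Markov's inequality we can fix $Y_1,Y_2$ with this property so that also $\|\sigma\|_2\le A^C$, and so that (6.7)–(6.9) hold conditionally with larger constants.

Send $Y_1,Y_2$. Then send $Z_1,Z_2,Z_3$ satisfying the bounds (6.8) and (6.9) without the expectations. By (6.7), a further $O(Kb/W)$ draws from $WYy_2$ determine $\mathcal F(Yy_2)$ uniformly within $\theta/32$. The receiver subtracts this approximation from $\mathcal F(Y\mathcal F^{-1}(Z_1\bar Z_2Z_3))$ and obtains a function $\sigma'$ with
$$\|\sigma'-\sigma-\mathcal F(Yy_3)\|_\infty\le\theta/16.$$
The set $B=\{|\sigma'|\ge\theta/8\}$ has measure at most $A^C$. It contains $B_1$ up to a set of measure $O(W^C/b)$. Since $|f|\le Q$, (6.4) gives $\|1_Bf\|_2\ge V^{-3}$. The total cost is $O((a+\log A)Kb/W)$, as required for $\gamma=V^{-3}$. $\square$

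## 7 Covering numbers for the time-frequency shift dictionary

Call $\Omega$ *framed* if there are at most $\delta_0^{-2}$ known pairs of unit vectors $(u_i,v_i)$ with $\max_i|\xi_{u_iv_i}|\ge\delta_0$ on $\Omega$. In Sections 7.1 and 7.2, $\Omega$ is known and framed, $|\Omega|\le ke^a$ with $a\ge1$, and $x$ is flat and supported in $\Omega$.

### 7.1 Vectors that correlate weakly with all ambiguity functions

**Lemma 7.1.** *Let $\max(K^{-1/2},b^{-1/5})\le\delta\le1$. If $\sum|x||\xi_{uv}|\le\delta$ for all unit vectors $u,v$, then $x$ can be described to accuracy $K$ at cost $O(\delta aKb)$.*

*Proof.* Put
$$H=\sqrt K\begin{pmatrix}0&\Gamma_x\\\Gamma_x^*&0\end{pmatrix},\qquad r=\frac{Kn}k,\qquad\|B\|_F=r^{-1/2}\|B\|_{S_2},$$
so that $\|H\|_F^2\le2$. Fix a smooth even function $g$, nondecreasing on $[0,\infty)$, with $g=0$ on $[0,\frac12]$ and $g=1$ on $[1,\infty)$. Then $g(H)$ has rank at most $8r$. Let
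$$m=\lceil10\beta^{41}\rceil,\qquad q=\lceil6b/m\rceil,\qquad T=\lceil CK(q\delta+\sqrt b)\rceil.$$
Form $H_0,\dots,H_m$ in the same way as $H$ from independent $T$-samples of $x$. Sending them costs $O(amT)=O(\delta aKb)$. Put $E_t=g(H_t)-g(H)$.

For a fixed unit vector $w$, (3.5) and the hypothesis give
$$(\mathbb E\|(H_t-H)w\|_2^q)^{1/q}\lesssim\sqrt{K/T}\,(1+\sqrt{q\delta})+q\sqrt K/T .$$
The same bound holds for $E_tw$. To see this, write $1-g$ as a Fourier integral and use
$$e^{isH_t}-e^{isH}=i\int_0^se^{i(s-s')H_t}(H_t-H)e^{is'H}\,ds'.$$
If the constant in $T$ is large, both moments are at most $1/4$. The same argument with second moments shows that, for fixed $B$,
$$\mathbb E\|(H_t-H)B\|_F^2+\mathbb E\|BE_t\|_F^2\lesssim b^{-1/2}\|B\|_F^2.\tag{7.1}$$

Define
$$\Pi=g(H_m)\cdots g(H_1),\qquad N=(H_0-Hg(H))E_m\cdots E_1,\qquad L=H_0\Pi-N.$$
Since $\|H-Hg(H)\|\le1$, successive conditioning gives $\mathbb E\|Nw\|_2^q\le2^q4^{-mq}$. Consider the vectors $w=(\pi(\mu)u_i,0)$ and $w=(0,\pi(\mu)v_i)$, of which there are at most $n^3$. With probability at least $1-1/n$, all of them satisfy
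$$\|Nw\|_2\le2^{1-m}.\tag{7.2}$$

The matrix
$$\Pi'=\Pi-E_m\cdots E_1=\sum_tg(H_m)\cdots g(H_{t+1})\,g(H)\,E_{t-1}\cdots E_1$$
has rank at most $8rm$, and $\|\Pi'\|_F\lesssim m$. Thus $L=Hg(H)\Pi+(H_0-Hg(H))\Pi'$ has rank $O(rm)$. Telescoping also gives
$$L-Hg(H)^m=\sum_tHg(H)^{m-t}E_t\,g(H_{t-1})\cdots g(H_1)+(H_0-H)\Pi'-(H-Hg(H))E_m\cdots E_1.$$
Put $F(s)=sg(s)^m$. By (7.1), with probability at least $3/4$,
$$\|L-F(H)\|_F\lesssim mb^{-1/4}.\tag{7.3}$$
Send samples satisfying (7.2) and (7.3).

Suppose they are admissible for both $x$ and $x^\circ$. Then $\Delta=L-L^\circ=N^\circ-N$ satisfies $\|\Delta\|_{S_1}\lesssim r\sqrt m$, and $\|\Delta w\|_2\le2^{2-m}$ for the vectors in (7.2). Let $\Gamma_y$ be the upper right block of $\Delta$, or the adjoint of its lower left block. Summing (3.2) over the framing pairs gives
$$\delta_0^2n^2\|y1_\Omega\|_2^2\lesssim\delta_0^{-2}\,2^{-m}\,nr\sqrt m .$$
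Since $x-x^\circ$ is supported in $\Omega$, this yields $|\langle\Delta,H-H^\circ\rangle_F|\lesssim\delta_0$.

The function $F$ is nondecreasing and $O(m)$-Lipschitz. Expanding in eigenbases of $H$ and $H^\circ$, we obtain
$$\|F(H)-F(H^\circ)\|_F^2\lesssim m\langle F(H)-F(H^\circ),H-H^\circ\rangle_F\lesssim m^2b^{-1/4}\le\delta.$$
Also $|s-F(s)|\le1$. Hence $x-x^\circ=x'+x''$, with $\|\Gamma_{x'}\|\le2K^{-1/2}$ and $\|x''\|_2^2\lesssim\delta/k$.

Finally, use the crude bound at cost $O(\delta aKb)$ to ensure $\|\Gamma_{x-x^\circ}\|\lesssim(\delta K)^{-1/2}$. Then $\|\Gamma_{x''}\|\lesssim(\delta K)^{-1/2}$ and $\|x'\|_2^2\lesssim1/k$. By (3.1), both $x'$ and $x''$ have $\|\cdot\|_{(4)}^4\lesssim1/(kK)$. $\square$

### 7.2 Diffuse vectors

**Proposition 7.2.** *Assume (6.1) and put $c_2=c_1/10$. If $x$ is $\eta$-diffuse, it can be described to accuracy $K$ at cost $O(\eta^{c_2}aKb)$.*

*Proof.* Let $\delta=\eta^{c_2}$. Suppose that $\sum|x||\xi_{uv}|>\delta$ for some $u,v$. Then $x'=|x|\operatorname{sgn}\xi_{uv}$ satisfies $\|\Gamma_{x'}\|>\delta$. At cost $O(ab/\delta^2)$, send a sample $z$ of $x'$ with $\|\Gamma_z-\Gamma_{x'}\|\le\delta/4$. The top singular vectors of $\Gamma_z$ give a known ambiguity function $\xi$ with $\sum|x||\xi|\ge\delta/2$. Remove from $x$ its restriction to $\{|\xi|\ge\delta/4\}$, which has mass at least $\delta/4$, and repeat.

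After at most $4/\delta$ steps, Lemma 7.1 applies to what remains. These steps cost $O(ab/\delta^3)=O(\delta aKb)$.

Each removed part has the form $(4/\delta)w\xi$ with $|w|\le|x|$, so $w$ is $\eta$-diffuse. Apply Proposition 6.1 to each $w$, with $K\delta^{-8}$ in place of $K$. By (3.3), the total error is at most $(4/\delta)^2(kK\delta^{-8})^{-1/4}=16(kK)^{-1/4}$. The total cost is $O(\delta^{-9}\eta^{c_1}aKb)=O(\delta aKb)$. $\square$

### 7.3 Proof of Theorem 2.3

Let $x\in\mathcal S_k$ and $R=\min(K,R_0)$. At cost $O(Kb)$, name a container $\Omega\in\mathcal C(R)$ for $\operatorname{supp}x$. Its size is at most $ke^a$, where $a=C\log^82R\lesssim\beta^{24}$. We treat three parts of $x$.

*The part outside $\Omega$.* If $K\le R_0$, this part is negligible by (3.1). Otherwise (5.1) and Lemma 5.1 show that $\lceil K\rceil$ draws give accuracy $K$. They cost $O(Kb)$.

*The unframed part.* The receiver removes from $\Omega$ sets of the form $\{|\xi_{uv}|\ge\delta_0\}$, as long as one of them contains at least $\delta_0k$ remaining points. This takes at most $e^a/\delta_0\le\delta_0^{-2}$ steps and needs no message. The removed set $\Omega_1$ is framed.

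The restriction $x'$ of $x$ to $\Omega\setminus\Omega_1$ satisfies the hypothesis of Lemma 5.2, and $\|\Gamma_{x'}\|\le2\delta_0$. It is negligible if $K\le\delta_0^{-2}$. Otherwise $\lceil Kb^{15/16}\rceil$ draws give accuracy $K$, at cost $O(aKb^{15/16})=O(Kb)$.

*The framed part.* Let $I=\lfloor(\log R)^{1/9}\rfloor$. If $I<i_0$, then $a=O(1)$ and the crude bound suffices. Otherwise run through $i=i_0,\dots,I$. At stage $i$, successively remove from $x1_{\Omega_1}$ its restrictions to members of $\mathcal C(2^i)$ that carry remaining mass greater than $2^{-i}$. There are at most $2^i$ such members. Naming all of them costs $O(4^Ib)=O(Kb)$.

The part removed at stage $i_0$ lies in a known set of size $O(k)$, so the crude bound applies to it. For $i_0\le i<I$ let $x_i$ be the part removed at stage $i+1$, and let $x_I$ be the final remainder. Each $x_i$ is $2^{-i}$-diffuse. It lies in a known framed set of size at most $ke^{a_i}$, where $a_i\lesssim i^8$ for $i<I$ and $a_I=a\lesssim I^{72}$.

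Apply Proposition 7.2 to $x_i$ with $K_i=2^{c_2i/2}K$. The errors add up to $O((kK)^{-1/4})$. The costs add up to
$$O\Big(Kb\sum_i i^{72}2^{-c_2i/2}\Big)=O(Kb).\qquad\square$$

## 8 Recovery with the random window

Let $L$ be a large power of $2$, and then let $c_3>0$ be small in terms of $L$. Both will be absolute constants, and the implied constants below do not depend on them. Take $k=\lfloor c_3n/b\rfloor$, which is at least $n/b^2$ for large $n$. Put
$$\mathcal U_k=\{x:\|x\|_2=1,\ \|x\|_1\le\sqrt k\}.$$

### 8.1 Approximation at all scales

Summing Theorem 2.3 over dyadic $K$ would lose a logarithm. Uniform convexity lets all scales share one budget. The entropy potential in [4] plays a similar role.

**Lemma 8.1.** *There are nested partitions $\mathcal A_j$ of $\mathcal U_k$ with $|\mathcal A_j|\le2^{2^j}$, and matrices $\Gamma_j$ depending only on the cell $A_j(x)$, such that for all $x\in\mathcal U_k$,*
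$$\sum_j2^{j/2}\|\Gamma_x-\Gamma_j\|_{S_4}^2\lesssim\sqrt{nkb}.$$

*Proof.* Let $\mathcal K$ be the unit ball of the norm $(\|x\|_2^2+k^{-3/4}\|x\|_{8/7}^2)^{1/2}$. This norm has the convexity required in Theorem 3.3, see [1]. By Hölder's inequality, $\mathcal U_k\subset\sqrt2\,\mathcal K$.

Order the entries of $x\in\mathcal K$ by decreasing modulus and split them into blocks of sizes $k_i=2^i$, $i\ge0$. The $i$-th block lies in $\min(k_i^{1/2},k^{3/8}k_i^{1/8})\,\mathcal S_{k_i}$. Put $d_i=|\log_2(k_i/k)|$. Given $K>0$, describe the corresponding element of $\mathcal S_{k_i}$ to accuracy $K_i=2^{-d_i/4}K$. The error in the block is $O(2^{-d_i/16}(k/K)^{1/4})$.

If $K_i<1$, this costs nothing, by (3.1). Otherwise, for $2^{d_i}\le b^8$, Theorem 2.3 gives the cost $O(K_ib)$. For $2^{d_i}>b^8$, the crude bound with $\Omega=G$ gives $O(K_ib^2)=O(2^{-d_i/8}Kb)$.

So $\mathcal K$ is covered by $e^{CKb}$ balls of radius $C(k/K)^{1/4}$ in $\|\cdot\|_{(4)}$. Apply Theorem 3.3 with $\rho=C(kb)^{1/4}$, choose a point in each cell, and use $\|\Gamma_x\|_{S_4}^2=\sqrt n\,\|x\|_{(4)}^2$. $\square$

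Put $r_j=L2^j$. From now on $j$ ranges over the integers with $2^j\ge b$ and $r_j\le n/4$.

**Lemma 8.2.** *For $x\in\mathcal U_k$ there are numbers $\sigma_j\ge0$ and partial isometries $U_j$ of rank $r_j$, depending only on $A_j(x)$, with the following properties. The $U_j$ have mutually orthogonal initial spaces and mutually orthogonal ranges. Moreover, with $D_x=\sum_j\sigma_jU_j$,*
$$\sum_jr_j\sigma_j^2\lesssim n,\qquad\operatorname{Re}\operatorname{tr}(D_x^*\Gamma_x)\ge n/40.$$

*Proof.* Proceed by induction on $j$. Compress $\Gamma_j$ to the orthogonal complements of the earlier initial spaces and ranges. Both complements have codimension less than $r_j$. Build $U_j$ from the top $r_j$ singular pairs of the compression, and let $\sigma_j$ be its $r_j$-th singular value.

Let $s_1\ge s_2\ge\dots$ be the singular values of $\Gamma_x$. They satisfy $\sum s_i^2=n$ and $s_1^2\le k$. Put $e_j=r_j^{1/2}\|\Gamma_x-\Gamma_j\|_{S_4}^2$. By Lemma 8.1, $\sum e_j\lesssim\sqrt{Lc_3}\,n$, which is an arbitrarily small multiple of $n$. Weyl's inequalities give
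$$s_{4r_j}-\sqrt{e_j/r_j}\le\sigma_j\le s_{r_j/2}+2\sqrt{e_j/r_j}.$$
We have $\sum r_js_{r_j/2}^2\le4n$ and $\sum r_js_{4r_j}^2\ge\frac14(n-8Lbk)\ge n/8$. Hence $n/20\le\sum r_j\sigma_j^2\lesssim n$. Finally, Hölder's inequality gives $\operatorname{Re}\operatorname{tr}(U_j^*\Gamma_x)\ge r_j\sigma_j-\sqrt{r_je_j}$. Multiply by $\sigma_j$, sum, and apply Cauchy–Schwarz. $\square$

### 8.2 Proof of Theorem 2.2

Let $g=\sqrt n\,h^R$. Let $\mathcal B$ be the event that $\|\Gamma_xg\|_2\le\theta\sqrt n$ for some $x\in\mathcal U_k$, where $\theta\le1$ is a small constant. We first show that $\mathbb P(\mathcal B)\le1/2$.

We decouple by the usual random splitting of coordinates [5]. Let $J\subset\mathbb Z_n$ be a uniformly random set independent of $g$. Put $w=g1_J$ and $w'=g-w$.

Let $M$ be the maximum of $r_j^{-1/2}\|U_j^*\pi(\lambda)w\|_2$ over all $j$, all cells of $\mathcal A_j$ and all $\lambda$. Let $M'$ be the corresponding maximum of $r_j^{-1/2}\|U_jg\|_2$. Lipschitz functions on a product of circles satisfy dimension-free Gaussian concentration [10]. Since $r_j\ge2^j\ge b$, a union bound gives $\mathbb EM+\mathbb EM'\lesssim1$.

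Define
$$\Xi=\sup_{x\in\mathcal U_k}\Big(-\operatorname{Re}\langle\Gamma_xw,D_xw'\rangle-\tfrac1{400}\|\Gamma_xw\|_2^2\Big)_+ .$$

*Lower bound for $\mathbb E\Xi$.* For fixed $g$ and $x$,
$$\mathbb E_J\langle\Gamma_xw,D_xw'\rangle=\tfrac14\big(\langle\Gamma_xg,D_xg\rangle-\operatorname{tr}D_x^*\Gamma_x\big),\qquad\mathbb E_J\|\Gamma_xw\|_2^2=\tfrac14(\|\Gamma_xg\|_2^2+n).$$
Also $\|D_xg\|_2\lesssim M'\sqrt n$. On $\mathcal B$, insert a vector $x$ that witnesses the event. Lemma 8.2 then gives
$$\mathbb E\Xi\ge\frac n{200}\,\mathbb P(\mathcal B)-C\theta n.\tag{8.1}$$

*Upper bound for $\mathbb E\Xi$.* Condition on $J$ and $w$. By Jensen's inequality, the expectation does not decrease if we replace $-w'$ by $\frac2{\sqrt\pi}\gamma$, where $\gamma$ is a standard complex Gaussian vector. Let $x=x(\gamma)$ be any measurable choice of a point of $\mathcal U_k$. Write $A_j=A_j(x)$, let $p_j$ be the probability of the realized cell $A_j$, and put $\gamma_j=U_j^*U_j\gamma$.

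Given $A_j$, the initial spaces of the $U_i$ with $i\le j$ are fixed. The conditional law of $(\gamma_i)_{i\le j}$ has density at most $1/p_j$ with respect to the standard Gaussian measure on their sum.

Let $\mathcal G_j$ be the increasing $\sigma$-fields generated by $A_j$ and $(\gamma_i)_{i<j}$. By the chain rule, the relative entropy of the law of $\gamma_j$ given $\mathcal G_j$ has mean at most $\log(1/p_j)$ given $A_j$. Let $\tilde\gamma_j$ be the image of $\gamma_j$ under the optimal transport map from this law to the standard Gaussian measure on the initial space of $U_j$. Then $\tilde\gamma_j$ is standard Gaussian given $\mathcal G_j$, and it is $\mathcal G_{j+1}$-measurable. Talagrand's transportation inequality [19] bounds the quadratic transport cost by twice the relative entropy, so
$$\mathbb E\big(\|\gamma_j-\tilde\gamma_j\|_2^2\mid A_j\big)\le2\log(1/p_j).\tag{8.2}$$

For each fixed $\lambda$, the sum $X_\lambda=\sum_j\sigma_j\langle U_j^*\pi(\lambda)w,\tilde\gamma_j\rangle$ is a martingale with conditionally Gaussian increments. Its total conditional variance is $O(M^2n)$. Therefore
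$$\mathbb E\Big|\sum_j\sigma_j\langle U_j^*\Gamma_xw,\tilde\gamma_j\rangle\Big|\le\sqrt k\,\mathbb E\max_\lambda|X_\lambda|\lesssim M\sqrt{kbn}.$$
The ranges of the $U_j$ are orthogonal, so
$$\frac2{\sqrt\pi}\Big|\sum_j\sigma_j\langle U_j^*\Gamma_xw,\gamma_j-\tilde\gamma_j\rangle\Big|\le\tfrac1{400}\|\Gamma_xw\|_2^2+C\sum_j\sigma_j^2\|\gamma_j-\tilde\gamma_j\|_2^2 .$$
The first term on the right is absorbed by the penalty in $\Xi$. Since $|\mathcal A_j|\le2^{2^j}$, we have $\mathbb E(\log(1/p_j)-2^j)_+\le1$. By (8.2) and $\sigma_j^2\lesssim n/r_j$, the last sum has mean at most a constant times
$$\mathbb E\sum_j2^j\sigma_j^2+\sum_j\frac n{r_j}\lesssim\frac nL .$$
Since the choice $x(\gamma)$ was arbitrary, $\mathbb E\Xi\lesssim\sqrt{kbn}+n/L$. With (8.1), this gives $\mathbb P(\mathcal B)\lesssim\sqrt{c_3}+1/L+\theta$, which is at most $1/2$ for suitable constants.

*Concentration.* Let $1\le k'\le k$. The function $g\mapsto\min_{x\in\mathcal U_{k'}}\|\Gamma_xg\|_2$ is $\sqrt{k'}$-Lipschitz, and it exceeds $\theta\sqrt n$ with probability at least $1/2$. By concentration on the product of circles, it exceeds $\theta\sqrt n/2$ with probability at least $1-2e^{-cn/k'}$. $\square$

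### 8.3 Proof of Theorem 2.1

Apply Theorem 2.2 with $9k$ in place of $k$. On the resulting event, every $z\in\mathbb C^G$ satisfies
$$\|z\|_2\le\frac{\|z\|_1}{3\sqrt k}+C\|\Gamma_zh^R\|_2 .$$
If $|S|\le k$, then $\|z\|_1\le\sqrt k\|z\|_2+\|z_{S^c}\|_1$. Hence
$$\|z_S\|_2\le\frac{\|z_{S^c}\|_1}{2\sqrt k}+\tfrac32C\|\Gamma_zh^R\|_2 .$$
This is the $\ell_2$-robust null space property of order $k$. By [7, Theorem 4.22], it implies the asserted error bound for every solution of (2.1). $\square$
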